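\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[equation]{Notations}
\newtheorem{defin}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\hZ}{\widehat Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{Vanishing of the Anomaly and Exact Denominators\\ for the Configuration Space Integral of Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Bott--Taubes anomaly vanishes in all degrees greater than one. Hence the configuration space integral of knots and links is the Kontsevich integral. We then replace Poirier's rationality theorem by an optimal one: over all knots with integral Gauss integral, the least common denominator of the degree $n$ part is exactly Minkowski's number $M(n)=2,24,48,5760,\dots$ We also find the exact denominator in each of Poirier's quotient spaces.
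\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Diagrams and their lattices}

A \emph{diagram} $\Gamma$ is a finite graph whose vertices are univalent (the \emph{legs}) or trivalent. It comes with a cyclic order on the legs and a cyclic order on the three edges at each trivalent vertex. Each component must contain a leg. We allow double edges but no looped edges. The degree of $\Gamma$ is half the number of vertices. We write $u_\Gamma$ for the number of legs, and $|\Gamma|$ for the number of automorphisms when the orientations of the trivalent vertices are forgotten.

Let $\A_n$ be the real vector space spanned by the classes $[\Gamma]$ of degree $n$ diagrams, modulo the AS, IHX and STU relations \cite{bn}. The space $\A=\prod_n\A_n$ is a commutative Hopf algebra. Its product is the connected sum, and its coproduct distributes the components of a diagram between the two factors. It is the completed polynomial algebra on its primitive part, which is spanned by the connected diagrams. The diagram with a single edge is called $\theta$.

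\begin{nota}
Let $\Lambda_n\subset\A_n$ be the lattice generated by the diagrams, or equivalently by the chord diagrams. Let $P_n\subset\Lambda_n$ be the subgroup generated by the \emph{trees}, that is, the connected and simply connected diagrams.

For an integer $k\le 2n$, let $\A_n^k$ be the quotient of $\A_n$ by the diagrams with $u_\Gamma<k$ all of whose components are chords or have at least three legs, as in \cite{p1}. Let $\Lambda_n^k$ be the image of $\Lambda_n$ in $\A_n^k$. Note that $\A_n^0=\A_n$.

Let $v_p$ be the $p$-adic valuation. \emph{Minkowski's number} $M(n)$ is defined by
\[
v_p(M(n))=v_p\big((pj)!\big)=j+v_p(j!),\qquad j=\fl{n/(p-1)},
\]
for all primes $p$. For $n=0,\dots,6$ it equals $1$, $2$, $24$, $48$, $5760$, $11520$, $2903040$.

Put $t_2=0$, $t_3=1$, and $t_p=p-1$ for $p\ge5$. Define $M(n,k)$ by
\begin{equation}\label{mnk}
v_p(M(n,k))=\max\big\{v_p\big((pj)!\,r!\big)\ :\ j,r\ge0,\ (p-1)j+r=n,\ t_pj\le 2n-k\big\}.
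\end{equation}
This number divides $M(n)$, and it equals $M(n)$ when $k\le n$ (Lemma \ref{arith}).
\end{nota}

\subsection{Statement of the main theorem}

The configuration space integral of a smooth knot $K\subset\R^3$ is
\[
Z(K)=\sum_\Gamma\frac{I_K(\Gamma)}{|\Gamma|}[\Gamma],\qquad I_K(\Gamma)=\int_{C_\Gamma}\bigwedge_{e}\phi_e^*\omega .
\]
Here $C_\Gamma$ is the space of configurations of the vertices in $\R^3$ with the legs on $K$ in the given cyclic order, $\phi_e\in S^2$ is the direction of the edge $e$, and $\omega$ is the rotation invariant area form of total mass $1$. We use the orientations of \cite{p1}. Let $Z_n$ be the degree $n$ part of $Z$, and let $Z_n^k$ be its image in $\A_n^k$.

By Bott and Taubes \cite{bt} and Altschuler and Freidel \cite{af}, $Z(K)$ is a well-defined grouplike element, and
\begin{equation}\label{vari}
Z(K)=Z^0(K)\exp\Big(\frac{I_K(\theta)}2\,a\Big).
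\end{equation}
In this formula $Z^0$ is an isotopy invariant, and $a=\sum_{n\geq1} a_n\in\A$ is a constant called the \emph{anomaly}, with $a_1=[\theta]$. The Gauss integral $I_K(\theta)$ takes every real value on each isotopy class.

\begin{theorem}\label{main}
Let $n\ge1$ and $k\le 2n$.

(1) If $I_K(\theta)$ is an integer, then $Z_n(K)$ belongs to the lattice generated by the elements
\[
\frac{[\tau_1]\cdots[\tau_l]}{\prod_m M(m)^{i_m}\,i_m!},
\]
where $\tau_1,\dots,\tau_l$ are trees of total degree $n$, and $i_m$ of them have degree $m$.

(2) The least positive integer $N$ such that $N Z_n^k(K)\in\Lambda_n^k$ whenever $I_K(\theta)$ is an integer is $N=M(n,k)$. In particular, the exact denominator of $Z_n$ is $M(n)$. Any trivial knot with Gauss integral $1$ attains these denominators, for all $n$ and $k$.
\end{theorem}

The main step is the following.

\begin{theorem}\label{ano}
The anomaly is $a=[\theta]$.
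\end{theorem}

Let $\hZ(K)$ be the Kontsevich integral of $K$ with the zero framing, in the normalisation of Le and Murakami \cite{lm}.

\begin{cor}\label{equal}
For every knot, $Z(K)=\hZ(K)\exp\big(I_K(\theta)[\theta]/2\big)$.
\end{cor}

Poirier's theorem \cite{p1,p2} puts $Z_n^k$ in a lattice generated by elements
\begin{equation}\label{old}
\frac{(u_\Gamma-k)!}{(3n-k)!\;2^{3n-u_\Gamma}}[\Gamma],
\end{equation}
where $\Gamma$ runs over a set of diagrams containing all products of trees with $u_\Gamma\ge k$. Theorem \ref{main}(1) implies this for every $k$, and it also implies the refinement announced in \cite{p2} (see Remark \ref{implies}). For the whole of $Z_n$, Poirier's denominators involve the primes up to $3n-3$, whereas $M(n)$ involves those up to $n+1$.

The anomaly was known to vanish in even degrees \cite{af}, in degree $3$ \cite{p2}, and, by a computer calculation of Poirier, in degree $5$ (see \cite{l2}). Yang \cite{ya} announced Theorem \ref{ano} in 1997, but the later accounts \cite{l1,l2,p2} treat it as an open question, and we do not use his work. Poirier and Lescop \cite{l1} reduced the comparison of $Z$ and $\hZ$ to this question.

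For the Kontsevich integral, denominator bounds were obtained by Le \cite{le}, by Lescop \cite{l1}, and by Alekseev, Podkopaeva and \v Severa \cite{aps}. The last bound is the best of these. It has $p$-adic valuation $\fl{pn/(p-1)^2-1/(p-1)}$ for $p\le n+1$, which gives $96$ in degree $3$ and $69120$ in degree $5$. On the way, \cite{aps} constructs $p$-adic associators with denominators $M(n)$, and leaves open whether that estimate is optimal. The bound $M(n)$ for $\hZ_n$ is a direct consequence of their construction, and we claim no novelty for it. What we add is Theorem \ref{ano}, which transfers the bound to $Z$, the refinements for trees and for $\A_n^k$, and the matching lower bounds.

Our proof of Theorem \ref{ano} borrows two tools. The first is a circle-equivariant propagator. Khoroshkin and Willwacher \cite{kw} used such propagators, with localisation, to compute an analogous sum over graphs without legs up to gauge equivalence. The second is the Gaussian representation of propagators, in the style of Mathai and Quillen \cite{mq}. Balduf and Gaiotto \cite{bg} and Wang and Williams \cite{ww} used it to prove vanishing theorems of Kontsevich's type; see also \cite{bh}. Lemma \ref{gauss} below is an equivariant version of their identity.

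\section{Sketch of proof of Theorem \ref{main}}

The element $a_n$ is a combination of integrals over spaces $W(\gamma)$, which fibre over the sphere of directions of a line. We shall prove two facts about it.

\smallskip
1) Each of these integrals may be replaced by an explicit integral $J_\gamma$ over a single fibre, without changing the sum (Proposition \ref{formula}).

2) If $\gamma$ has degree at least $2$, then $J_\gamma=0$ (Proposition \ref{zero}).
\smallskip

These facts give Theorem \ref{ano}. The first one is needed because the original integrals do not vanish individually, even in degree $3$ \cite[Section 7]{p2}.

Corollary \ref{equal} then follows from the theorem of Poirier and Lescop \cite[Section 1]{l1}, which we recall. The anomaly $a$, written $2\alpha$ there, is a combination of diagrams with two legs. For a link whose components have zero Gauss integral, $Z$ is obtained from the Kontsevich integral with zero framing by replacing every chord by $a$. When $a=[\theta]$ this substitution is the identity. So $Z^0=\hZ$, and (\ref{vari}) gives the corollary.

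The remainder of the proof is algebraic. In Section \ref{upper} we bound the denominators of $\hZ$, project to the primitive part, and exponentiate again. This gives part (1) and the upper bound in part (2). In Section \ref{lower} we evaluate divided powers of two weight systems on the trivial knot, which gives the lower bound.

\section{Change of propagator}

\subsection{The spaces $W(\gamma)$}

Let $\gamma$ be a connected diagram of degree $n$, with a linear order on its legs. Let $U$, $T$, $V=U\cup T$ and $E$ be its sets of legs, trivalent vertices, vertices and edges. From $2\#E=\#U+3\#T$ and $\#V=2n$ we get
\begin{equation}\label{count}
\#E=\#T+n.
\end{equation}
Choose an orientation of each edge.

\begin{defin}
For $x\in S^2$, let $W_x(\gamma)$ be the space of injective maps $V\to\R^3$ which send $U$ increasingly into the oriented line $\R x$, modulo translations along $x$ and positive dilations. Its dimension is $2\#E-2$. Let $W(\gamma)$ be the bundle over $S^2$ with fibres $W_x(\gamma)$.
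\end{defin}

These spaces are oriented as in \cite[Section 6.1]{p1}. The orientation of $W_x(\gamma)$ is induced by one of the vector space $\R^U\times(\R^3)^T$. It is compatible with rotations, and it changes when one edge or one trivalent vertex is reversed. The anomaly is defined by
\[
a_n=\sum_\gamma\frac{[\gamma]}{|\gamma|}\int_{W(\gamma)}\bigwedge_{e\in E}\phi_e^*\omega .
\]
The sum is over the isomorphism classes of such $\gamma$, and $|\gamma|$ counts the automorphisms that preserve the linear order. (In \cite{p1} the maps are only required to be injective on edges, which adds a null set.)

We use the usual compactification of $W(\gamma)$ into a manifold with corners, on which $x$ and the $\phi_e$ are smooth \cite{bt}, \cite[Section 10.3]{l3}. It has a codimension one face for each $A\subsetneq V$ such that $\#A\ge2$ and $A\cap U$ is an interval, possibly empty. A point of this face consists of a direction $x$, a configuration of the quotient graph $\gamma/A$, and an infinitesimal configuration of $A$. The latter is taken modulo dilations and translations; if $A$ contains legs, they lie on a line of direction $x$. The directions of the edges inside $A$ are read on the infinitesimal configuration, and the other directions on that of $\gamma/A$.

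\subsection{List of the faces}

It is known that $a_n$ does not depend on the volume form of $S^2$ \cite[Proposition 10.13]{l3}. We need to let the form depend on $x$ as well, so we go through the faces again. Write $(x,v)$ for a point of $S^2\times S^2$.

\begin{lemma}\label{change}
Let $\eta$ be a one-form on $S^2\times S^2$ that changes sign under $(x,v)\mapsto(x,-v)$. Then
\[
a_n=\sum_\gamma\frac{[\gamma]}{|\gamma|}\int_{W(\gamma)}\bigwedge_{e\in E}(x,\phi_e)^*\big(\omega(v)+d\eta\big).
\]
\end{lemma}

\begin{proof}
Consider the closed form $\rho=\omega(v)+d(\lambda\eta)$ on $[0,1]\times S^2\times S^2$, where $\lambda$ is the coordinate of $[0,1]$. It is odd in $v$, so the integrals below do not depend on the orientations of the edges. Its integral over each sphere $\{(\lambda,x)\}\times S^2$ is $1$.

By Stokes' theorem, the difference between the two sides is a sum of integrals of $\bigwedge_e(\lambda,x,\phi_e)^*\rho$ over the products of $[0,1]$ with the faces. The integrand has top degree. It therefore vanishes if the face carries a vector field, nonzero almost everywhere, along which $x$ and all the $\phi_e$ are constant. We regard $A$ as a subgraph of $\gamma$ and distinguish four cases.

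(a) \emph{$A$ is not connected and is not a pair of legs.} Translating one component of $A$ in the direction $x$, inside the infinitesimal configuration, gives such a vector field.

(b) \emph{$A$ is connected, $\#A\ge3$, and a trivalent vertex of $A$ has exactly one edge in $A$.} Sliding this vertex along that edge gives such a vector field.

(c) \emph{$A$ is connected, and a trivalent vertex $b$ of $A$ has exactly two edges in $A$.} Orient these edges as $b'\to b$ and $b\to b''$, where $b'=b''$ is allowed. In the infinitesimal configuration, move $b$ to $b'+b''-b$. This is an involution of the face, defined outside a null set, and it reverses the orientation. It fixes $x$, exchanges the directions of the two edges, and preserves the other directions. So it preserves the integrand, and the integral is zero.

Since $\gamma$ is connected and $A\ne V$, some edge leaves $A$. If $A$ is connected, the end of this edge in $A$ is trivalent and has one or two edges in $A$. So only the following case remains.

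(d) \emph{$A$ is a pair of consecutive legs, or the pair of ends of a simple edge.} In the first case the face is the configuration space $W(\gamma/A)$. In the second case it is $W(\gamma/A)\times S^2$, and integration over $S^2$ removes the factor of the contracted edge. In both cases we obtain the integral over $[0,1]\times W(\gamma/A)$ of the product of the forms of the edges of $\gamma/A$. The terms with a given quotient $\gamma/A$ add up to this integral times an IHX or STU relation. This is the standard cancellation \cite[Sections 5 and 6.1]{p1}, \cite[Section 10.3]{l3}; its signs and multiplicities come from the orientations and automorphisms, and do not involve $\rho$.

Such a relation is incomplete only when it is an STU relation containing disconnected diagrams. This happens when the vertex $A$ lies on the line and separates $\gamma/A$ into two parts. Dilating one part about that vertex then gives a vector field as above, so the integral is zero.
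\end{proof}

\subsection{A propagator adapted to the line}

\begin{prop}\label{formula}
Fix $x\in S^2$ and put $h_e=\langle x,\phi_e\rangle$. Then
\[
a_n=\sum_\gamma\frac{[\gamma]}{|\gamma|}J_\gamma,\qquad\text{where}\qquad
J_\gamma=\int_{W_x(\gamma)}\ \sum_{e\in E}h_e\bigwedge_{e'\ne e}\phi_{e'}^*\omega .
\]
\end{prop}

\begin{proof}
We have $8\pi\,\omega(v)=\langle v,dv\times dv\rangle$, where products of vector valued forms include the wedge product. On $S^2\times S^2$, put
\[
\xi=x\times dx,\qquad \nabla v=dv-\xi\times v,\qquad \eta=\frac1{4\pi}\langle v,\xi\rangle .
\]
Then $\xi\times\xi=d\xi=8\pi\,x\,\omega(x)$. Using $|v|=1$ we find
\begin{align*}
\langle v,\nabla v\times\nabla v\rangle&=\langle v,dv\times dv\rangle+2\langle dv,\xi\rangle+\langle v,\xi\times\xi\rangle,\\
8\pi\,d\eta&=2\langle dv,\xi\rangle+2\langle v,d\xi\rangle .
\end{align*}
Hence
\begin{equation}\label{split}
\omega(v)+d\eta=\frac1{8\pi}\langle v,\nabla v\times\nabla v\rangle+\langle x,v\rangle\,\omega(x).
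\end{equation}
The form $\eta$ is odd in $v$, so Lemma \ref{change} applies to it.

Lift a tangent vector $\dot x$ of $S^2$ to $W(\gamma)$ by rotating the whole configuration with angular velocity $x\times\dot x$. These lifts form a complement to the tangent spaces of the fibres, and $(x,\phi_e)^*\nabla v$ vanishes on them. So the pull-back of the first term of (\ref{split}) is annihilated by the lifts, and it restricts to $\phi_e^*\omega$ on the fibres. The pull-back of the second term is $h_e\,\omega(x)$.

In the product over $E$, exactly one edge must therefore contribute its second term. The integral over the fibre is $J_\gamma$, which is independent of $x$ by rotation invariance, and $\omega(x)$ has total mass $1$.
\end{proof}

\section{Vanishing of the anomaly}

Take $x=(0,0,1)$, and let $(y_b,z_b,t_b)$ be the position of a vertex $b$. Thus $y_b=z_b=0$ for the legs, and we regard $y$ and $z$ as vectors of $\R^T$.

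We introduce a parameter $s_e>0$ for each edge. If $e$ goes from $b$ to $b'$, put
\[
(\alpha_e,\beta_e,\zeta_e)=s_e\,(y_{b'}-y_b,\ z_{b'}-z_b,\ t_{b'}-t_b).
\]
Then $\alpha=SCy$ and $\beta=SCz$, where $S$ is the diagonal matrix of the $s_e$ and $C$ is the $E\times T$ incidence matrix. The matrix $C$ is injective, because $\gamma$ is connected and has a leg. Put
\[
\sigma=\sum_{e\in E}d\alpha_e\wedge d\beta_e .
\]

\subsection{A Gaussian integral}

\begin{lemma}\label{gauss}
The integral of $e^{-|\alpha|^2-|\beta|^2}\sigma^j$ along the variables $(y,z)$, which is a differential form in $s$, is zero unless $j=\#T$.
\end{lemma}

\begin{proof}
Put $q=\#T$. The integral has degree $2j-2q$. So it suffices to show that the integral of $e^{-|\alpha|^2-|\beta|^2}e^\sigma$ is a constant.

The matrix $L=C^tS^2C$ is positive definite, and $|\alpha|^2+|\beta|^2=y^tLy+z^tLz$. Since $S$ is diagonal, we have $dS\wedge dS=0$ and $C^tS\,dS\,C=\frac12dL$. Therefore
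\[
\sigma=dy^t\,L\,dz+\tfrac12\,y^t\,dL\,dz+\tfrac12\,dy^t\,dL\,z ,
\]
with wedge products understood. Put
\[
X=\tfrac12L^{-1}dL,\qquad Dy=dy+Xy,\qquad Dz=dz+Xz,\qquad G=LX^2 .
\]
The matrix $G=\frac14\,dL\,L^{-1}dL$ is an antisymmetric matrix of two-forms, and
\[
\sigma=(Dy)^tL\,Dz-y^tGz .
\]
Only the $q$-th power of $(Dy)^tL\,Dz$ contains all the $dy_b$ and $dz_b$. So, up to a sign depending only on $q$, our integral is
\[
\det L\int e^{-y^tLy-z^tLz-y^tGz}\,dy\,dz .
\]
The entries of $G$ are nilpotent and commute with each other, so the usual Gaussian formulas apply. Integration over $z$ gives the factor
\[
\pi^{q/2}(\det L)^{-1/2}\exp\big(\tfrac14\,y^tGL^{-1}G^ty\big),\qquad\text{where}\quad GL^{-1}G^t=-LX^4 .
\]
After integration over $y$, the result is
\[
\pi^q\det\big(1+\tfrac14X^4\big)^{-1/2}=\pi^q\exp\Big(\frac12\sum_{l\ge1}\frac{(-1)^l}{l\,4^l}\tr X^{4l}\Big).
\]
Now $X$ is a matrix of one-forms. Moving the first factor of $\tr X^{4l}$ past the $4l-1$ others gives $\tr X^{4l}=-\tr X^{4l}$. All these traces vanish, and the result is $\pi^q$.
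\end{proof}

\subsection{Proof of Theorem \ref{ano}}

\begin{prop}\label{zero}
If $\gamma$ has degree $n\ge2$, then $J_\gamma=0$.
\end{prop}

\begin{proof}
Use the translations and dilations to impose $\sum_bt_b=0$ and $\sum_bt_b^2=1$. Up to null sets, this identifies $W_x(\gamma)$ with $B\times\R^T\times\R^T$, where $B$ is the open part of this sphere on which the legs are correctly ordered. The orientation is a product orientation. On $(0,\infty)^E\times W_x(\gamma)$, consider the form of top degree
\[
\Theta=\Big(e^{-|\zeta|^2}\bigwedge_{e\in E}d\zeta_e\Big)\wedge e^{-|\alpha|^2-|\beta|^2}\frac{\sigma^{\#E-1}}{(\#E-1)!}.
\]
We integrate it in two ways.

First, write $(\alpha_e,\beta_e,\zeta_e)=r_e\phi_e$. For each configuration, $r_e$ is a positive multiple of $s_e$, so we may use the $r_e$ as coordinates in place of the $s_e$. We have
\begin{gather*}
\frac{\sigma^{\#E-1}}{(\#E-1)!}=\sum_e\bigwedge_{e'\ne e}d\alpha_{e'}\wedge d\beta_{e'},\\
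d\zeta_{e'}\wedge d\alpha_{e'}\wedge d\beta_{e'}=4\pi r_{e'}^2\,dr_{e'}\wedge\phi_{e'}^*\omega,\qquad d\zeta_e=h_e\,dr_e+r_e\,dh_e .
\end{gather*}
The term $r_e\,dh_e$ does not contribute, since it would produce a form of degree $2\#E-1$ on $W_x(\gamma)$. Thus
\[
\Theta=\sum_e\Big(e^{-|r|^2}\prod_{e'\ne e}4\pi r_{e'}^2\Big)\bigwedge_{e'\in E}dr_{e'}\wedge h_e\bigwedge_{e'\ne e}\phi_{e'}^*\omega .
\]
The $\phi_e$ extend smoothly to the compactification, so $\Theta$ is absolutely integrable. The integral over $r$ is the same for each term, and
\[
\int\Theta=\pm\frac{\sqrt\pi}2\,\pi^{3(\#E-1)/2}\,J_\gamma .
\]

Second, return to the coordinates $(s,t,y,z)$ and integrate over $(y,z)$ first, as Fubini's theorem allows. The first factor of $\Theta$ involves only $s$ and $t$. The second factor is a multiple of the form of Lemma \ref{gauss}, with $j=\#E-1$. By (\ref{count}), $j=\#T+n-1\neq\#T$. Hence $\int\Theta=0$.
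\end{proof}

Propositions \ref{formula} and \ref{zero} prove Theorem \ref{ano}, and with it Corollary \ref{equal}.

\section{Upper bounds}\label{upper}

\subsection{Minkowski's numbers}

For a sequence $\mathbf i=(i_1,i_2,\dots)$ of nonnegative integers with $\sum m\,i_m=n$, put
\[
d(\mathbf i)=\prod_mM(m)^{i_m}\,i_m!\,.
\]

\begin{lemma}\label{arith}
The following hold.

(i) $M(m)M(m')$ divides $M(m+m')$.

(ii) For $m\ge1$, $m!$ divides $M(m-1)$, and $2^mm!$ divides $M(m)$.

(iii) $d(\mathbf i)$ divides $M(n)$.

(iv) $d(\mathbf i)$ divides $2^e\,e!$, where $e=\sum(2m-1)\,i_m$.

(v) $M(n,k)$ divides $M(n)$, with equality if $k\le n$.
\end{lemma}

\begin{proof}
Part (i) holds because $b!\,b'!$ divides $(b+b')!$. Part (ii) follows from $v_p(m!)\le\fl{(m-1)/(p-1)}$ and $v_2(M(m))=m+v_2(m!)$.

For (iii) and (iv), recall that $(b!)^i\,i!$ divides $(bi)!$ when $b\ge1$. Fix $p$ and put $j=\fl{m/(p-1)}$. If $j\ge1$, then
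\[
v_p\big(M(m)^i\,i!\big)\le v_p\big((pji)!\big)\le v_p(M(im)).
\]
If $j=0$, the two ends satisfy the same inequality, because $i!$ divides $M(im)$. With (i), this gives (iii).

Next, $v_2(M(m))=v_2((2m)!)\le2m-1$, and $pj\le2m-1$ for odd $p$. So $M(m)$ divides $2^{2m-1}(2m-1)!$, and (iv) follows.

Finally, in (\ref{mnk}) we have $v_p((pj)!\,r!)\le v_p\big(M((p-1)j)\,M(r)\big)\le v_p(M(n))$. Equality holds for $j=\fl{n/(p-1)}$, and this value of $j$ is allowed when $k\le n$.
\end{proof}

\subsection{The Kontsevich integral}\label{kont}

We use two published results.

First, by \cite[Section 3.2]{aps}, for every prime $p$ there is a Drinfeld associator $\Phi$ over $\Q_p$, with hexagon parameter $1$, whose coefficients in degree $n$ belong to $M(n)^{-1}\Z_p$.

Second, by \cite{lm}, the Kontsevich integral of a framed link can be computed from any associator by cutting the link into elementary tangles. A crossing contributes $e^{\pm H/2}$, where $H$ is the chord between its two strands. A change of parentheses contributes $\Phi^{\pm1}$, with some strands duplicated or reversed. Each maximum contributes a series $\nu$, the inverse of the series obtained by placing $\Phi$ on a zigzag. The result is rational and does not depend on the associator. We may use an associator over $\Q_p$, since $\Q_p$ embeds in $\mathbb C$ as a field.

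\begin{defin}
A series of chord diagrams over $\Q_p$ is \emph{$j$-admissible} if it vanishes in degrees less than $j$ and, for $n\ge j$, its degree $n$ part is $M(n-j)^{-1}$ times a $\Z_p$-combination of chord diagrams.
\end{defin}

\begin{prop}\label{bound}
If $I_K(\theta)$ is an integer, then $M(n)Z_n(K)\in\Lambda_n$.
\end{prop}

\begin{proof}
By Lemma \ref{arith}(i), any composition of a $j$-admissible series with a $j'$-admissible one is $(j+j')$-admissible. In particular, the inverse of a $0$-admissible series with constant term $1$ is $0$-admissible. Duplicating and reversing strands preserve admissibility.

Hence $\Phi^{\pm1}$ and $\nu$ are $0$-admissible. So are $e^{\pm H/2}$ and $\exp(I_K(\theta)[\theta]/2)$, by Lemma \ref{arith}(ii). Corollary \ref{equal} now shows that the rational element $M(n)Z_n(K)$ lies in $\Lambda_n\otimes\Z_p$. This holds for every $p$, so it lies in $\Lambda_n$.
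\end{proof}

\subsection{Proof of Theorem \ref{main}(1)}

Let $\Pi$ be the projection of $\A$ onto its primitive part that kills $1$ and all products of two elements of positive degree. The next lemma is a form of the fact that the primitive elements generate the algebra of chord diagrams over $\Z$ \cite{la}.

\begin{lemma}
For $m\geq1$ we have $\Pi(\Lambda_m)=P_m$.
\end{lemma}

\begin{proof}
Call a diagram a forest if its components are trees. Chord diagrams are forests, so it is enough to show that $\Pi[\Gamma]\in P_m$ for every forest $\Gamma$. We use induction on the number of components. A tree is fixed by $\Pi$. If there are several components, we can reach their product by exchanging adjacent legs of different components. By STU, each exchange alters the class by a forest with one component fewer, and $\Pi$ kills the final product.
\end{proof}

Suppose that $I_K(\theta)$ is an integer. Since $Z(K)$ is grouplike, it equals $\exp(\sum c_m)$ with $c_m$ primitive of degree $m$, and $c_m=\Pi(Z_m(K))$. Proposition \ref{bound} and the lemma give $M(m)\,c_m\in P_m$. Part (1) now follows from
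\begin{equation}\label{expand}
Z_n(K)=\sum_{\mathbf i}\frac1{d(\mathbf i)}\prod_m\big(M(m)\,c_m\big)^{i_m}.
\end{equation}

\begin{remark}\label{implies}
A product $\Gamma$ of trees of type $\mathbf i$ has $e=\sum(2m-1)i_m=3n-u_\Gamma$ edges. By Lemma \ref{arith}(iv), $Z_n$ is therefore an integral combination of elements $[\Gamma]/(2^e\,e!)$ with $\Gamma$ a product of trees. This contains the refinement announced in \cite{p2}. If $u_\Gamma<k$, then $\Gamma$ vanishes in $\A_n^k$. Otherwise $(3n-k)!/(u_\Gamma-k)!$ is a product of $e$ consecutive positive integers, so it is a multiple of $e!$. We thus recover (\ref{old}).
\end{remark}

\subsection{The quotients $\A_n^k$}

\begin{lemma}
For $m\ge3$, every tree of degree $m$ is a rational combination of connected diagrams with $m$ legs.
\end{lemma}

\begin{proof}
Such a tree $\tau$ has $m+1$ legs, and two of them are attached to the same trivalent vertex. By AS, exchanging the positions of these two legs turns $[\tau]$ into $-[\tau]$. This exchange is a product of exchanges of adjacent legs. By STU, each of them alters the class by a connected diagram with $m$ legs.
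\end{proof}

\begin{prop}\label{upk}
If $I_K(\theta)$ is an integer, then $M(n,k)\,Z_n^k(K)\in\Lambda_n^k$.
\end{prop}

\begin{proof}
Trees of degrees $1$ and $2$ have two and three legs respectively. By the lemma, the term $\mathbf i$ of (\ref{expand}) is a combination of diagrams with $2n-i_2-\sum_{m\ge3}m\,i_m$ legs, whose components are chords or have at least three legs. So this term vanishes in $\A_n^k$ unless
\begin{equation}\label{survive}
i_2+\sum_{m\ge3}m\,i_m\le2n-k .
\end{equation}
We show that (\ref{survive}) implies $v_p(d(\mathbf i))\le v_p(M(n,k))$ for every $p$.

For $p=2$, this is Lemma \ref{arith}(iii), because $j=n$ is allowed in (\ref{mnk}).

For $p=3$, put $n'=\sum_{m\ge2}m\,i_m$, $j=\fl{n'/2}$ and $r=n-2j$. Then $r\ge i_1$, and $j\le2n-k$ by (\ref{survive}). Since $M(1)$ is prime to $3$, Lemma \ref{arith}(iii) gives
\[
v_3(d(\mathbf i))\le v_3\big(i_1!\,M(n')\big)\le v_3\big(r!\,(3j)!\big).
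\]

For $p\ge5$, put $n'=\sum_{m\ge3}m\,i_m$, $j=\fl{n'/(p-1)}$ and $r=n-(p-1)j$. Then $r\ge i_1+i_2$, and $(p-1)j\le2n-k$ by (\ref{survive}). Since $M(1)$ and $M(2)$ are prime to $p$, we get
\[
v_p(d(\mathbf i))\le v_p\big(i_1!\,i_2!\,M(n')\big)\le v_p\big(r!\,(pj)!\big).\qedhere
\]
\end{proof}

\section{Lower bounds}\label{lower}

A \emph{weight system} of degree $m$ is a linear form on $\A_m$. We call it \emph{integral} if it is integer valued on $\Lambda_m$. Weight systems are multiplied by the dual of the coproduct, so that $(ww')(Z)=w(Z)\,w'(Z)$ for a grouplike element $Z$.

If $w$ is integral and has positive degree, then $w^j/j!$ is integral. Indeed, its value on a chord diagram is the sum, over the unordered partitions of the chords into $j$ nonempty groups, of the products of the values of $w$ on the groups.

Let $\ell$ be the weight system of degree $1$ with $\ell([\theta])=1$. Let $w_m$ be the degree $m$ part of the Alexander--Conway weight system. We use the following properties of the latter. It is integral and multiplicative, it vanishes on $\theta$, and for a trivial knot $O$ it satisfies \cite{bng}
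\begin{equation}\label{conway}
\sum_mw_m(\hZ(O))\,h^m=\frac h{e^{h/2}-e^{-h/2}}=\Big(\sum_{i\ge0}\frac{h^{2i}}{4^i\,(2i+1)!}\Big)^{-1}.
\end{equation}
Moreover, $w_m$ vanishes on the connected diagrams with fewer than $m$ legs \cite[Section 5]{va}.

The last property extends to all diagrams. By exchanging legs of different components, a diagram with $u$ legs can be written as a combination of products of connected diagrams with at most $u$ legs in total. If $u<m$, one factor of each product has fewer legs than its degree.

\begin{prop}\label{lowk}
Let $O$ be a trivial knot with Gauss integral $1$. If $N$ is a positive integer such that $NZ_n^k(O)\in\Lambda_n^k$, then $M(n,k)$ divides $N$.
\end{prop}

\begin{proof}
For each $p$ we exhibit an integral weight system $w$ of degree $n$ that factors through $\A_n^k$ and satisfies $v_p\big(w(Z_n(O))\big)=-v_p(M(n,k))$. This suffices, since $Nw(Z_n(O))$ is an integer. Note that $\ell(Z(O))=1/2$.

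For $p=2$, take $w=\ell^n/n!$. It vanishes on every diagram with a trivalent vertex, so it factors through $\A_n^k$. Its value on $Z_n(O)$ is $1/(2^nn!)$, whose valuation is $-v_2(M(n))=-v_2(M(n,k))$.

For odd $p$, choose $(j,r)$ realising the maximum in (\ref{mnk}), and take
\[
w=\frac{w_{p-1}^{\,j}}{j!}\cdot\frac{\ell^{\,r}}{r!}.
\]
Let $\Gamma$ be a diagram whose components are chords or have at least three legs, and suppose that $w([\Gamma])\ne0$. Then the components of $\Gamma$ can be divided into $r$ chords and $j$ groups of degree $p-1$ on which $w_{p-1}$ does not vanish. For $p\ge5$, each group has at least $p-1$ legs, by the property above. For $p=3$, each group consists of two chords or of one component with at least three legs. In both cases each group has at least $2(p-1)-t_p$ legs. So $u_\Gamma\ge2n-t_pj\ge k$, and $w$ factors through $\A_n^k$.

Put $g=w_{p-1}(Z(O))$. By Corollary \ref{equal}, it is the coefficient of $h^{p-1}$ in (\ref{conway}). In the series being inverted there, the coefficients of degree less than $p-1$ are $p$-integral, and that of degree $p-1$ has valuation $-1$. Hence $v_p(g)=-1$. Since $Z(O)$ is grouplike,
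\[
w(Z_n(O))=\frac{g^j}{j!\;2^r\,r!}.
\]
This has valuation $-j-v_p(j!)-v_p(r!)=-v_p\big((pj)!\,r!\big)$, as required.
\end{proof}

Propositions \ref{upk} and \ref{lowk} complete the proof of Theorem \ref{main}.

\section{Other results}

\subsection{Links}

For a link, Formula (\ref{vari}) holds with one exponential factor acting on each component, and with the same anomaly \cite{p2}. The theorem of Poirier and Lescop and the formula of Le and Murakami also hold for links. The proofs of Corollary \ref{equal} and Proposition \ref{bound} therefore give the following.

\begin{cor}
Suppose that each component of a link has an integral Gauss integral, and give it this integer as its framing. Then the configuration space integral of the link equals its framed Kontsevich integral, and $M(n)$ times its degree $n$ part is an integral combination of chord diagrams.
\end{cor}

\subsection{Division by the trivial knot}

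Poirier \cite[Section 7]{p1} suggests studying $Z(K)/Z(O)$, where $O$ is a trivial knot. This normalisation gains two degrees.

\begin{prop}
If $K$ and $O$ have the same Gauss integral and $n\ge2$, then the degree $n$ part of $Z(K)/Z(O)$ belongs to $M(n-2)^{-1}\Lambda_n$.
\end{prop}

\begin{proof}
By Corollary \ref{equal}, the quotient equals $1+(\hZ(K)-\hZ(O))/\hZ(O)$. Since $\hZ(O)^{-1}$ is $0$-admissible, it is enough to show that $\hZ(K)-\hZ(O)$ is $2$-admissible for every $p$.

Crossing changes express $K-O$ as a signed sum of singular knots with one double point, each standing for the difference of its resolutions. Further crossing changes reduce each of them to a planar figure-eight curve, whose two resolutions are trivial. So $K-O$ is an integral combination of singular knots with two double points.

Arrange the strands at each double point to be oriented upwards. In the formula of Subsection \ref{kont}, corrected to zero framing, a double point contributes $e^{Y/2}-e^{-Y/2}$, where $Y$ is $H$ minus an isolated chord on one of the strands. This series is $1$-admissible, because $2^{m-1}m!$ divides $M(m-1)$ for odd $m$. All the other factors are $0$-admissible.
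\end{proof}

Unlike Theorem \ref{main}(2), this bound is not claimed to be optimal. We have not determined the exact denominators of $Z(K)/Z(O)$, nor those of $\log Z(K)$.

\end{document}
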